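# Primarity of noncommutative $L_p$-spaces: a dichotomy for injective factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $1<p<\infty$, $p\ne2$, and let $M$ be an infinite-dimensional injective factor with separable predual. We prove that $L_p(M)$ is primary if and only if $M$ is semifinite. The negative half holds for all type III factors with separable predual, injective or not.

## 1. Introduction

A Banach space $X$ is *primary* if $X=Y\oplus Z$ implies that $Y$ or $Z$ is isomorphic to $X$. We ask for which factors $M$ the space $L_p(M)$ is primary. All von Neumann algebras below have separable predual, and $R$ is the hyperfinite $\mathrm{II}_1$ factor.

**Previous results.** The space $L_p(0,1)$ is primary, by work of Enflo and Maurey [Ma] and of Alspach, Enflo and Odell [AEO]. Arazy [Ar] proved that the Schatten classes $L_p(B(\ell_2))$ are primary. Blower [Bl] treated $B(\ell_2)$, and Arias and Farmer [AF] treated tensor products of $\ell_p$-spaces.

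For factors of types II and III, the known results concern isomorphic classification:

- Haagerup, Rosenthal and Sukochev [HRS] classified the $L_p$-spaces of hyperfinite semifinite algebras.
- Huang and Sukochev [HS] proved that, for $p<2$, the $L_p$-space of a type III algebra does not embed in that of a semifinite algebra.
- Gao, Huang and Zhu [GHZ] classified the $L_p$-spaces of hyperfinite type III algebras in terms of the flow of weights.

These theorems compare one $L_p$-space with another and do not treat arbitrary complemented subspaces. To my knowledge, for $1<p<\infty$, $p\neq2$, primarity of $L_p(M)$ was undecided for every factor not of type I.

**New results.** We say that the identity *factors through* $T$ if $I=BTA$ for some bounded operators $A,B$.

**Theorem A.** *Let $1<p<\infty$ and let $M=R$ or $R\bar\otimes B(\ell_2)$. For every bounded operator $T$ on $L_p(M)$, the identity factors through $T$ or through $I-T$. The space $L_p(M)$ is primary.*

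**Theorem B.** *Let $M$ be any type III factor. For $1<p<2$ there is a decomposition $L_p(M)=Y\oplus Z$ in which neither summand contains a subspace isomorphic to $L_p(M)$. Hence $L_p(M)$ is not primary for $1<p<\infty$, $p\ne2$.*

With Arazy's theorem and Connes' classification [C3], this gives the following.

**Corollary.** *Let $1<p<\infty$, $p\ne2$, and let $M$ be an infinite-dimensional injective factor. Then $L_p(M)$ is primary if and only if $M$ is semifinite.*

We do not treat $p=1$ or non-injective factors of type II.

**Method.** The key idea of [AF] is to pass to a sparse subarray of a tensor product, on which an arbitrary operator stabilizes and becomes almost scalar. For Theorem A we apply this to the infinite tensor product $R=\bigotimes M_2$, selecting tensor factors as well as matrix indices. A random partial trace makes the coefficients stabilize.

Arias and Farmer also show that a bounded triangular projection can destroy primarity. For Theorem B we use an alternating sum of triangular truncations of the modular group. Lemmas 5 and 6 are inspired by the equi-integrability arguments of [HRS, RX].

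## 2. Quoted results

Throughout, $(\varepsilon_i)$ are independent random signs on a probability space $\Omega$, and $1<p<\infty$. Put $\|(x_i)\|_c=\|(\sum x_i^*x_i)^{1/2}\|_p$ and $\|(x_i)\|_r=\|(x_i^*)\|_c$.

**(F1) Khintchine inequalities** [LP, PX2]. The norm of $\sum\varepsilon_ix_i$ in $L_p(\Omega;L_p(M))$ is equivalent to $\max(\|(x_i)\|_c,\|(x_i)\|_r)$ if $p\ge2$. It is equivalent to $\inf_{x_i=a_i+b_i}(\|(a_i)\|_c+\|(b_i)\|_r)$ if $p\le2$.

**(F2) Martingales** [PX1]. For increasing trace-preserving conditional expectations $E_i$, martingale differences are unconditional in $L_p$. Also $\|(E_ix_i)\|_c\le C_p\|(x_i)\|_c$, and likewise for rows.

**(F3) Multipliers.** Every $L_p(M)$ is UMD, and triangular truncation is bounded on $L_p(R\bar\otimes B(\ell_2))$ [PX2]. Let $(\sigma_t)$ be a strongly continuous group of isometries of a UMD space, and let $\phi(u)=\int f(t)e^{itu}dt$ belong to $C_c^\infty(\mathbb R)$. Bourgain's Marcinkiewicz theorem [Bo] and transference [CW] give
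$$\Big\|\int f(t)\sigma_t\,dt\Big\|\le C\Big(\|\phi\|_\infty+\sup_{n\in\mathbb Z}\int_{2^n\le|u|\le2^{n+1}}|\phi'|\Big).$$

**(F4) Haagerup spaces** [PX2, FK]. The core $\mathcal C$ of $N$ carries a trace $\tau$ and a flow $\vartheta$ with $\tau\vartheta_s=e^{-s}\tau$. The space $L_p(N)$ consists of the $\tau$-measurable $y$ with $\vartheta_s(y)=e^{-s/p}y$. Such a $y$ has singular values $\mu_t(y)=t^{-1/p}\|y\|_p$. Hölder's inequality holds. An inclusion with a faithful normal conditional expectation induces an isometric inclusion of $L_p$-spaces.

**(F5) Almost periodic states.** Every type III factor contains, with faithful normal expectation, a type III factor $M_0$ having a faithful normal state whose modular operator is diagonalizable. For type $\mathrm{III}_\lambda$ with $0\le\lambda<1$, take the factor itself [C1, C2]. A type $\mathrm{III}_1$ factor contains the Araki–Woods factor with expectation [HM, §3].

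## 3. Proof of Theorem A

Let $X=L_p(R\bar\otimes Q)$, where $Q=\mathbb C$ or $B(\ell_2)$. By duality we may assume $p\ge2$. Fix a free ultrafilter $\mathcal U$ on $\mathbb N$. We write WOT for the weak operator topology.

Orthogonal corners of $R$ show that $\ell_p(X)$ is complemented in $X$, so $X\cong\ell_p(X)$. By Pełczyński's decomposition method, the factorization statement therefore implies primarity.

Write $R=\bigotimes_{n\ge1}M_2$. For $F\subset\mathbb N$, let $R_F$ be generated by the tensor factors indexed by $F$, and let $E_F$ be the expectation onto $R_F\bar\otimes Q$.

The space $X$ has an unconditional finite-dimensional decomposition, with coordinate projections $D_n$. For $Q=\mathbb C$ this is (F2). For $Q=B(\ell_2)$, take the differences of the natural projections onto $R_{[1,n]}\otimes M_n$. On $R\otimes M_N$, these projections differ from the expectations onto $(R_{[1,n]}\otimes M_n)\oplus\mathbb C^{N-n}$ only on the complemented copy of $\ell_p^N$ formed by the scalar diagonal matrices. So (F2) applies again.

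Since $R\cong R\bar\otimes R$, the space $L_p(\Omega;X)$ is isometric to a complemented subspace of $X$. After compressing, it suffices to consider $T\in B(L_p(\Omega;X))$ and to factor $I_X$ through $T$ or $I-T$. Define operators on $X$ by
$$T_{kl}x=\mathbb E[\varepsilon_kT(\varepsilon_lx)],\qquad S=\text{WOT-}\lim_{k\to\mathcal U}T_{kk}.$$
Replacing $T$ by $I-T$ replaces $S$ by $I-S$.

### 3.1. From averages to factorizations

A set $\mathcal A$ of operators is *R-bounded* if $\|\sum\varepsilon_iA_ix_i\|\le C\|\sum\varepsilon_ix_i\|$ for all finite sequences $A_i\in\mathcal A$ and vectors $x_i$.

**Lemma 1.** *Let $\mathcal A,\mathcal B\subset B(X)$, with $\mathcal A$ and $\{B^*:B\in\mathcal B\}$ R-bounded. If $I_X$ lies in the WOT-closed convex hull of $\{BSA:A\in\mathcal A,\ B\in\mathcal B\}$, then $I_X$ factors through $T$.*

*Proof.* Each $D_n$ has finite rank. So we can partition $\mathbb N$ into finite sets $K_n$ and choose $A_i\in\mathcal A$, $B_i\in\mathcal B$ and $t_i\ge0$ with $\sum_{i\in K_n}t_i=1$, such that
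$$\Big\|\sum_{i\in K_n}B_i'SA_i'-D_n\Big\|\le2^{-n-2}.$$
Here $A_i'=\sqrt{t_i}A_iD_n$ and $B_i'=\sqrt{t_i}D_nB_i$ for $i\in K_n$.

We have $T_{kl}\to0$ in the WOT when one index tends to infinity and the other is fixed. Since $A_i'$ and $B_i'$ have finite rank, we can choose $k_1<k_2<\cdots$ inductively so that
$$\|B_i'(T_{k_ik_l}-\delta_{il}S)A_l'\|\le2^{-i-l-2}\qquad\text{for all }i,l.$$

Put $\mathbf Ax=\sum_i\varepsilon_{k_i}A_i'x$. By R-boundedness, (F1) and unconditionality, in that order,
$$\|\mathbf Ax\|\lesssim\Big\|\sum_n\sum_{i\in K_n}\varepsilon_i\sqrt{t_i}D_nx\Big\|\lesssim\Big\|\sum_n\varepsilon_nD_nx\Big\|\lesssim\|x\|.$$
In the same way, $x^*\mapsto\sum_i\varepsilon_{k_i}(B_i')^*x^*$ is bounded from $X^*$ to $L_{p'}(\Omega;X^*)$. Let $\mathbf B$ be its adjoint. Tested on finitely supported vectors, $\mathbf BT\mathbf A=\sum_{i,l}B_i'T_{k_ik_l}A_l'$. Hence $\|\mathbf BT\mathbf A-I\|\le1/2$, and $\mathbf BT\mathbf A$ is invertible. ∎

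### 3.2. Partial traces

Let $W_F$ be the set of finite tensor products of Pauli matrices supported in $F$. These are self-adjoint unitaries, and they form an orthonormal basis of $L_2(R_F)$. For finite $F$, define an operator on $L_p(R_F\otimes Q)$ by the weak limit
$$S_Fx=\lim_{m\to\mathcal U}\ \operatorname*{Av}_{w\in W_{[1,m]\setminus F}}E_F\big(S(xw)w\big).$$
Then $\|S_F\|\le\|S\|$ and $(I-S)_F=I-S_F$.

For a linear map $\theta$ on $R_F$, let $\|\theta\|_{cb}=\sup_N\|\theta\otimes\mathrm{id}\|_{B(L_p(R_F\otimes M_N))}$. This is a finite norm on a finite-dimensional space. It is unchanged by tensoring $\theta$ with the identity of $M_2$.

**Lemma 2.** *If $Q=\mathbb C$, then for every bounded $S$ and finite $F$,*
$$\sum_{n\notin F}\|S_{F\cup\{n\}}-S_F\otimes\mathrm{id}\|_{cb}^2\le C_{|F|}\|S\|^2.\tag{1}$$

*Proof.* Fix $v,v'\in W_F$ and $m$. Consider the matrix
$$K=\big[\tau_R(v'w'S(vw))\big]_{w',w\in W_{[1,m]\setminus F}}\in\bigotimes_{n\in[1,m]\setminus F}M_4.$$
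Since $p\geq 2$, each column has Euclidean norm at most $\|S(vw)\|_2\le\|S\|$. So the normalized Hilbert–Schmidt norm of $K$ is at most $\|S\|$.

Let $K^{(n)}$ be the expectation of $K$ onto the $n$th tensor factor, and let $\operatorname{tr}$ be the normalized trace. The elements $K^{(n)}-\operatorname{tr}(K)1$ are mutually orthogonal components of $K$. Hence
$$\sum_n\|K^{(n)}-\operatorname{tr}(K)1\|_2^2\le\|S\|^2.$$
As $m\to\mathcal U$, $\operatorname{tr}K$ tends to the $(v',v)$ entry of $S_F$, and $K^{(n)}$ tends to the $(v',v)$ block of $S_{F\cup\{n\}}$. Sum over $v,v'$ and use equivalence of norms in finite dimensions. ∎

### 3.3. Stabilization

For $F,J\subset\mathbb N$, let $Z(F,J)=L_p(R_F)$ if $Q=\mathbb C$. If $Q=B(\ell_2)$, let $Z(F,J)$ be the closed span of the spaces $L_p(R_F)\otimes e_{ij}$ with $i<j$ in $J$. The natural projections onto these subspaces are uniformly bounded, by (F3).

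The next lemma follows Steps 1–4 of [AF, §3], interlaced with the choice of tensor factors.

**Lemma 3.** *There are $\lambda\in\mathbb C$ and increasing sequences $(n_r)$, $(j_r)$ with the following property. Put $F_r=\{n_1,\dots,n_r\}$ and $J_r=\{j_1,\dots,j_r\}$. For every $r$, the compression of $S_{F_r}$ to $Z(F_r,J_r)$ is within $1/4$ of $\lambda I$.*

*Proof.* First let $Q=B(\ell_2)$, and write
$$S_F(x\otimes e_{ij})=\sum_{k,l}\theta_F^{ij,kl}(x)\otimes e_{kl}.$$
Define
$$\theta_F^{ik}=\lim_{j\to\mathcal U}\theta_F^{ij,kj},\qquad\theta_F=\lim_{i\to\mathcal U}\theta_F^{ii},\qquad\lambda=\theta_\emptyset.$$
Lemma 2, applied to the matrix coefficients of $S$, shows that each family $(\theta^{ij,kl}_F)_F$ satisfies (1). The bound is uniform, so the limit families also satisfy (1).

For fixed $F$, we have $\theta_F^{ij,kl}\to0$ when $j$ alone, or $l$ alone, tends to infinity. Also $\theta_F^{ik}\to0$ when $i$ alone, or $k$ alone, tends to infinity. Indeed, columns of Schatten classes are Hilbert spaces. So for $v,v'\in W_F$ the matrices $[\tau_R(v'\theta_F^{ij,kj}(v))]_{k,i}$ have norm at most $\|S\|$ on $\ell_2$, and so does their limit in $j$.

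Introduce the following error families, each indexed by $F$:
$$d^0=\theta-\lambda\,\mathrm{id},\qquad d^{ik}=\theta^{ik}-\delta_{ik}\theta,\qquad d^{ij,kl}=\theta^{ij,kl}-\delta_{jl}\theta^{ik}\quad(i<j,\ k<l).$$
Let $\mathcal D_r$ be the finite list of those whose indices all lie in $J_r$. Thus $\mathcal D_0=\{d^0\}$, and $d^0_\emptyset=0$.

Suppose $F_{r-1}$ and $J_{r-1}$ are chosen. By the preceding limits, each new error $d_{F_{r-1}}$ tends to zero as $j_r\to\mathcal U$. Choose $j_r>j_{r-1}$ with
$$\sum_{d\in\mathcal D_r\setminus\mathcal D_{r-1}}\|d_{F_{r-1}}\|_{cb}\le2^{-r-3}.$$
Then use (1) to choose $n_r>n_{r-1}$ with
$$\sum_{d\in\mathcal D_r}\|d_{F_r}-d_{F_{r-1}}\otimes\mathrm{id}\|_{cb}\le2^{-r-3}.$$
Telescoping gives $\sum_{d\in\mathcal D_r}\|d_{F_r}\|_{cb}\le1/4$.

On $Z(F_r,J_r)$, the compression of $S_{F_r}-\lambda I$ equals $\sum_{d\in\mathcal D_r}d_{F_r}\otimes L_d$. For the three kinds of error, $L_d(x)$ is respectively
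$$x,\qquad e_{ki}\,x\sum_{l>k}e_{ll},\qquad e_{ki}\,x\,e_{jl}.$$
These maps multiply on the left and right by contractions, so the estimate follows.

For $Q=\mathbb C$, take $\theta_F=S_F$ and use only the error $d^0$. ∎

### 3.4. Conclusion

Let $Z=Z(\bigcup F_r,\bigcup J_r)$, with natural projection $P$. We check that $X$ is isomorphic to a complemented subspace of $Z$. This is clear if $Q=\mathbb C$.

Otherwise $Z$ is isometric to the strictly upper triangular part $\mathcal T$ of $X$. The upper triangular part with the diagonal is isometric to $\mathcal T$, by shifting columns. The strictly lower part is isometric to $\mathcal T$, by transposing in both $R$ and $B(\ell_2)$. Thus $X\cong\mathcal T\oplus\mathcal T$. The even–even and odd–odd entries give a complemented copy of this sum in $\mathcal T$.

For $r\ge1$ and $w\in W_{\mathbb N\setminus F_r}$, put
$$A_{r,w}x=E_{F_r}(x)w,\qquad B_{r,w}x=E_{F_r}(xw).$$
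The unitary $w$ commutes with $R_{F_r}\otimes Q$. So multiplying $E_{F_r}(x)$ by $w$ changes neither its modulus nor that of its adjoint. By (F1) and (F2), the family $\{A_{r,w}\}$ is R-bounded on both $L_p$ and $L_{p'}$. Moreover $B_{r,w}^*=A_{r,w}$.

Let $S'$ be a WOT cluster point of $(S_{F_r}E_{F_r})_r$. It belongs to the WOT-closed convex hull of $\{B_{r,w}SA_{r,w}\}$. Lemma 3 gives $\|PS'|_Z-\lambda I\|\le1/4$.

If $|\lambda|\ge1/2$, then $PS'|_Z$ is invertible, so $I_X=B_0S'A_0$ for some bounded $A_0,B_0$. Lemma 1, applied to $\{A_{r,w}A_0\}$ and $\{B_0B_{r,w}\}$, factors $I_X$ through $T$. Otherwise $|1-\lambda|\ge1/2$, and the same argument applies to $I-T$. This proves Theorem A. ∎

## 4. Proof of Theorem B

Fix $1<p<2$ and put $\gamma=1/p-1/2$. Let $N$ be a von Neumann algebra with a faithful normal state, with density $k\in L_1(N)$ and modular operator $\Delta$. We use the notation of (F4). The tracial norms of the core $\mathcal C$ are written $\|\cdot\|_{1,\tau}$ and $\|\cdot\|_{2,\tau}$.

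For a Borel set $U\subset\mathbb R$, put $\chi_U=1_U(\log k)\in\mathcal C$. Then $\chi_{\mathbb R}=1$, $\tau(\chi_{(u,\infty)})=e^{-u}$ and $\vartheta_s(\chi_U)=\chi_{U+s}$.

### 4.1. Modular spectral subspaces

For a Borel set $\Lambda\subset\mathbb R$, define
$$X_\Lambda=\overline{\{(1_\Lambda(\log\Delta)\xi)\,k^\gamma:\xi\in L_2(N)\}}\subset L_p(N).$$

**Lemma 4.**

*(a) If $\Lambda$ is a union of sets of the form $\{2^n\le|u|<2^{n+1}\}$, then $L_p(N)=X_\Lambda\oplus X_{\mathbb R\setminus\Lambda}$.*

*(b) For any $\Lambda$, if $U,V$ are compact and $(U-V)\cap\overline\Lambda=\emptyset$, then $\chi_Uy\chi_V=0$ for all $y\in X_\Lambda$.*

*Proof.* Let $\sigma_t(y)=k^{it}yk^{-it}$. For $\phi$ and $f$ as in (F3), put $P_\phi=\int f(t)\sigma_t\,dt$. On the dense subspace $L_2(N)k^\gamma$ we have
$$P_\phi(\xi k^\gamma)=(\phi(\log\Delta)\xi)k^\gamma.$$

(a) Approximate $1_\Lambda$ pointwise by functions $\phi\in C_c^\infty$ for which the bounds in (F3) are uniform. The operators $P_\phi$ converge strongly to a bounded projection with range $X_\Lambda$ and kernel $X_{\mathbb R\setminus\Lambda}$.

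(b) Choose $\phi=1$ on $U-V$ and $\phi=0$ on $\Lambda$. Then $P_\phi y=0$. The map $y\mapsto z=\chi_Uy\chi_V$ is bounded into $L_1(\mathcal C,\tau)$, because $p>1$ and $\tau(\chi_U)<\infty$. Hence $\int f(t)k^{it}zk^{-it}dt=0$.

On the other hand, this integral equals $z$. For $z\in\chi_UL_2(\mathcal C,\tau)\chi_V$, that follows from the joint spectral theorem for left and right multiplication by $\log k$. It extends to $\chi_UL_1(\mathcal C,\tau)\chi_V$ by density. ∎

### 4.2. Measuring mass in the core

The operators $\chi_Uy\chi_V$ need not lie in $L_p(N)$, so we extend the functional $\|y\|_p^p$. Let $\Phi(t)=t^2$ for $t\le1$ and $\Phi(t)=2t-1$ for $t\ge1$. Since $1<p<2$, the constant $\kappa=\int_0^\infty\Phi(t^{-1/p})dt$ is finite. On $L_1(\mathcal C,\tau)+L_2(\mathcal C,\tau)$ define
$$m(y)=\kappa^{-1}\tau(\Phi(|y|))=\kappa^{-1}\inf_{y=a+b}\big(2\|a\|_{1,\tau}+\|b\|_{2,\tau}^2\big).\tag{2}$$
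To check the second equality, write $y=u|y|$ and $z=u\min(|y|,1)$. For any decomposition $y=a+b$,
$$\tau(\Phi(|y|))=2\tau(z^*y)-\|z\|_{2,\tau}^2\le2\|a\|_{1,\tau}+\|b\|_{2,\tau}^2,$$
with equality when $b=z$.

By (F4), $m(y)=\|y\|_p^p$ for $y\in L_p(N)$. We use six further properties.

- **(m1)** $m$ is convex, $m(ayb)\le m(y)$ for contractions $a,b\in\mathcal C$, and $m(\sum_1^ny_i)\le n\sum_1^nm(y_i)$.
- **(m2)** $\mathbb E\,m(\sum\varepsilon_iy_i)\le\sum m(y_i)$.
- **(m3)** $\sum m(f_iy_if_i)\le\mathbb E\,m(\sum\varepsilon_iy_i)$ for mutually orthogonal projections $f_i$.
- **(m4)** For each $\delta>0$ there is $C_\delta$ such that $m(ay)$ and $m(ya)$ are at most $\delta+C_\delta\|a\|_{2,\tau}^2$, for all contractions $a\in\mathcal C$ and all $y$ in the unit ball of $L_p(N)$.
- **(m5)** For $y\in L_p(N)$ and a projection $f$, both $m(fy)$ and $m(yf)$ are at most $C\tau(f)^{1-1/p}\|y\|_p$.
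- **(m6)** $m(e^{s/p}\chi_Uy\chi_U)=e^s\,m(\chi_{U+s}y\chi_{U+s})$ for $y\in L_p(N)$.

Properties (m1) and (m2) follow from the infimum in (2). For (m3), take an independent set of signs $\varepsilon_i'$ and apply (m1) to
$$\sum f_iy_if_i=\mathbb E\Big[\Big(\sum\varepsilon_i\varepsilon_i'f_i\Big)\Big(\sum\varepsilon_iy_i\Big)\Big(\sum\varepsilon_i'f_i\Big)\Big].$$
For (m4), use $m(ay)\le1$ and dominated convergence in
$$\mu_{2t}(ay)\le\min(1,t^{-1/2}\|a\|_{2,\tau})\,t^{-1/p}.$$
For (m5), use $\|fy\|_{1,\tau}\le\int_0^{\tau(f)}\mu_t(y)\,dt$. For (m6), apply $\vartheta_{-s}$ to $\chi_{U+s}y\chi_{U+s}$.

### 4.3. Rows, columns and diagonals

Call a subset $H$ of an $L_p$-space *flat* if
$$\mathbb E\Big\|\sum_{i=1}^n\varepsilon_iy_i\Big\|_p^p\le n^{p/2}\qquad\text{for all $n$ and all }y_1,\dots,y_n\in H.$$
Linear contractions preserve flatness. If $\rho\ge0$ and $\|\rho\|_1\le1$, then Hölder's inequality shows that $\{\xi\rho^\gamma:\|\xi\|_2\le1\}$ and $\{\rho^\gamma\xi:\|\xi\|_2\le1\}$ are flat.

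**Lemma 5.** *For each $\delta>0$ there is $K_\delta$ with the following property. For every flat $H\subset L_p(N)$ there is a projection $f\in\mathcal C$ with $\tau(f)\le K_\delta$ and $m(f^\perp yf^\perp)\le\delta$ for all $y\in H$.*

*Proof.* Choose $\alpha>0$ with $\kappa^{-1}\int_0^\infty\Phi(\min(\alpha,t^{-1/p}))dt\le\delta/2$. Start with $f=0$. If some $z=f^\perp yf^\perp$ with $y\in H$ has $m(z)>\delta$, put
$$g=1_{(\alpha,\infty)}(|z|)\vee1_{(\alpha,\infty)}(|z^*|)\le f^\perp.$$
Then $\tau(g)\le2\alpha^{-p}$ and $m(gyg)\ge m(z1_{(\alpha,\infty)}(|z|))>\delta/2$. Replace $f$ by $f+g$ and repeat. After $n$ steps, (m3) gives $n\delta/2\le n^{p/2}$. Since $p<2$, the number of steps is bounded in terms of $p$ and $\delta$. ∎

Lemma 5 shows that the mass of $y$ meets a finite projection on at least one side. The next lemma controls both sides.

**Lemma 6.** *For each $c>0$ there is $r\in\mathbb N$ with the following property. Given flat sets $H_1,\dots,H_r,H_1',\dots,H_r'\subset L_p(N)$, there is a projection $g\in\mathcal C$ of finite trace such that*
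$$\operatorname*{Av}_{a,b\le r}m(gy_{ab}g)\ge c/12$$
*for every array $y_{ab}\in H_a\cap H_b'$ satisfying $\|\sum_a\pm y_{a,\pi(a)}\|_p^p\ge cr$ for all signs and all permutations $\pi$.*

*Proof.* Put $\delta=c/1000$ and choose an integer $n\ge C_\delta K_\delta/\delta$. Choose $r$ so that $6C(nK_\delta)^{1-1/p}r^{1/p}\le\delta r$, with $C$ from (m5).

Lemma 5 gives projections $f_a$ for $H_a$ and $f_b'$ for $H_b'$. Let $g$ be the supremum of all of them. For an array as in the statement, put $\beta=\operatorname{Av}m(gy_{ab}g)$.

Choose $a,b_1,\dots,b_n\in\{1,\dots,r\}$ and $i\in\{1,\dots,n\}$ independently and uniformly. Put
$$P_l=f'_{b_1}\vee\dots\vee f'_{b_l}\quad(P_0=0),\qquad P=P_{i-1},\qquad d=P_i-P_{i-1},\qquad y=y_{a,b_i}.$$
Then
$$g^\perp yP^\perp=g^\perp yP_i^\perp+g^\perp yf_a^\perp d+g^\perp yf_ad.$$
The first two terms have $m\le\delta$, by the choice of $f'_{b_i}$ and $f_a$. The increments $P_l-P_{l-1}$ are orthogonal, so $\mathbb E\|f_ad\|_{2,\tau}^2\le K_\delta/n$. By (m4), the third term has $\mathbb E\,m\le2\delta$. Thus $\mathbb E\,m(g^\perp yP^\perp)\le12\delta$. By symmetry, $\mathbb E\,m(P^\perp yg^\perp)\le12\delta$.

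Since $P\le g$, we have
$$P^\perp yP^\perp=g^\perp yP^\perp+(g-P)yg^\perp+(g-P)y(g-P).$$
Hence $\mathbb E\,m(P^\perp yP^\perp)\le72\delta+3\beta$. The pair $(a,b_i)$ is uniform and independent of $P$. We can therefore fix $P$ with $\tau(P)\le nK_\delta$ and
$$\operatorname*{Av}_{a,b}m(P^\perp y_{ab}P^\perp)\le72\delta+3\beta.$$

Let $Y=\sum_a\varepsilon_ay_{a,\pi(a)}$, with $\pi$ a uniformly random permutation. By (m2), $\mathbb E\|Y\|_p\le r^{1/p}$. Split $Y=P^\perp YP^\perp+PY+P^\perp YP$. Then (m1), (m2) and (m5) give
$$cr\le\mathbb E\,m(Y)\le3r(72\delta+3\beta)+\delta r.$$
So $9\beta\ge c-217\delta$, and hence $\beta\ge c/12$. ∎

### 4.4. Test vectors in a type III factor

Let $M_0$ be a type III factor with a faithful normal state $\varphi$ whose modular operator $\Delta_\varphi$ is diagonalizable. Let $h\in L_1(M_0)$ be its density.

Say that a partial isometry $u$ has *degree* $s$ if $\sigma_t^\varphi(u)=e^{-ist}u$ for all $t$. Then $u^*u$ and $uu^*$ lie in the centralizer of $\varphi$, and
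$$uh^\alpha=e^{\alpha s}h^\alpha u\quad(\alpha>0),\qquad\varphi(uu^*)=e^{-s}\varphi(u^*u).\tag{3}$$

**Lemma 7.** *Let $a>0$, and let $\mathcal Q$ be a finite partition of $1$ into projections of the centralizer. There are countably many partial isometries $u_i$, of degrees $s_i\ge a$, such that the projections $q_i=u_iu_i^*$ form a partition of $1$ refining $\mathcal Q$, and $\sum e^{-s_i}u_i^*u_i\le1$.*

*Proof.* Let $f,g$ be nonzero projections in the centralizer and let $\delta>0$. We first find a nonzero partial isometry in $fM_0g$ of some degree $s$ with $e^{-s}<\delta$.

The projection $f$ dominates infinitely many orthogonal copies of $g$. So some $v\in fM_0g$ has $v^*v=g$ and $\varphi(vv^*)<\delta\varphi(g)$. Equivalently,
$$\|\Delta_\varphi^{1/2}(vh^{1/2})\|_2^2<\delta\|vh^{1/2}\|_2^2.$$
Thus $vh^{1/2}$ has a nonzero component at an eigenvalue $e^{-s}<\delta$. By the mean ergodic theorem, the averages of $e^{ist}\sigma_t^\varphi(v)$ converge weakly to a nonzero eigenoperator in $fM_0g$. Its polar part is the required partial isometry.

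Now take a maximal family of nonzero partial isometries $u_i$ of degrees $s_i\ge a$ such that the $q_i$ are orthogonal, each $q_i$ lies under a member of $\mathcal Q$, and $B=\sum e^{-s_i}u_i^*u_i\le1$.

Suppose $\sum q_i\ne1$. Some $q\in\mathcal Q$ has $f=q(1-\sum q_i)\ne0$. By (3), $\varphi(B)=\sum\varphi(q_i)<1$. Hence $g=1_{[0,1-\delta]}(B)\ne0$ for some $0<\delta<e^{-a}$. Since $B+\delta g\le1$, the first part of the proof enlarges the family, a contradiction. ∎

We apply the lemma inductively, starting with $\mathcal Q_0=\{1\}$ and $n_1=1$. At stage $j$:

1. Apply Lemma 7 to $\mathcal Q_{j-1}$ and $a_j=2^{n_j}+3j$.
2. Keep a finite subfamily $(u_i)_{i\in I_j}$ with $\sum_{i\in I_j}\varphi(q_i)\ge1/2$. We take the index sets $I_j$ disjoint.
3. Let $\mathcal Q_j$ be a finite partition in the centralizer that refines $\mathcal Q_{j-1}$ and contains these $q_i$.
4. Put $b_j=\max_{i\in I_j}s_i$, and choose $n_{j+1}$ with $2^{n_{j+1}}>b_j+3j$.

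Define
$$G_j=\{t:a_j-2j\le|t|\le b_j+2j\}\subset\{t:2^{n_j}<|t|<2^{n_{j+1}}\}.\tag{4}$$
These sets are now fixed, independently of any embedding. Let $D$ be the abelian von Neumann algebra generated by all the $\mathcal Q_j$.

Fix $j$. Choose a random subset $J\subset I_j$ by including each $i$ independently with probability $e^{-s_i}$. Put
$$u_J=\sum_{i\in J}u_i,\qquad A_J=u_J^*u_J=\sum_{i\in J}u_i^*u_i.$$
Then $\mathbb EA_J\le1$ and $\mathbb E\varphi(A_J)\ge1/2$. Independence gives $\mathbb EA_J^2\le(\mathbb EA_J)^2+\mathbb EA_J\le2$.

Call $J$ *good* if $\varphi(A_J)\ge1/4$ and $\varphi(A_J^2)\le144$. By Cauchy–Schwarz, the first condition has probability at least $1/32$. By Markov's inequality, the second fails with probability at most $1/72$. Thus
$$\mathbb P(J\text{ is good})\ge1/64.\tag{5}$$
For good $J$ we have $\varphi(A_J)\le12$. Hölder's inequality between the exponents $p/2<1<2$ also gives $\varphi(A_J^{p/2})\ge12c_0$, where $c_0>0$ depends only on $p$.

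For good $J$ and a unitary $w\in D$, define
$$x_{J,w}=12^{-1/p}\,wu_Jh^{1/p},\qquad\rho_J=\tfrac1{12}\sum_{i\in J}e^{s_i}q_ih.$$
By (3), $\|\rho_J\|_1=\varphi(A_J)/12\le1$. The vector $\xi=12^{-1/2}wu_Jh^{1/2}$ has $\|\xi\|_2\le1$, and
$$x_{J,w}=\rho_J^\gamma\,\xi=12^{-\gamma}\xi\,h^\gamma,\qquad\|x_{J,w}\|_p^p=\varphi(A_J^{p/2})/12\ge c_0.\tag{6}$$

### 4.5. Gaps prevent embeddings

**Proposition 8.** *If $\overline\Lambda\cap G_j=\emptyset$ for infinitely many $j$, then $L_p(M_0)$ does not embed isomorphically in $X_\Lambda$.*

*Proof.* Suppose there is an embedding $T$, normalized so that $c_1\|x\|_p^p\le\|Tx\|_p^p\le\|x\|_p^p$. Put $c=c_0c_1$ and $\eta=c/300$, and take $r$ from Lemma 6.

Since $M_r\otimes M_0\cong M_0$, we may regard $T$ as defined on $L_p(M_r\otimes M_0)$, with the same constants. Use the unnormalized trace on $M_r$, and put $T_{ab}x=T(e_{ab}\otimes x)$. Each $T_{ab}$ is a contraction into $X_\Lambda$.

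*Step 1: the test vectors have mass in a finite corner.* For good $J\subset I_j$, the sets
$$H_a^J=\{T_{ab}(\rho_J^\gamma\xi):b\le r,\ \|\xi\|_2\le1\},\qquad H_b'=\{T_{ab}(\xi h^\gamma):a\le r,\ \|\xi\|_2\le1\}$$
are flat, as one sees from the densities $e_{aa}\otimes\rho_J$ and $e_{bb}\otimes h$. By (6), the array $(T_{ab}x_{J,w})_{a,b}$ satisfies the hypotheses of Lemma 6 for every $w$.

Take the supremum of the resulting projections over the finitely many good $J\subset I_j$. This gives a projection $g_j$ of finite trace with
$$\operatorname*{Av}_{a,b}m\big(g_jT_{ab}(x_{J,w})g_j\big)\ge25\eta\tag{7}$$
for all good $J\subset I_j$ and all unitaries $w\in D$.

*Step 2: a spectral window can be removed.* The sets $H_b'$ do not depend on $j$. By Lemma 5, there is a projection $f$ of finite trace with $m(f^\perp yf^\perp)\le\eta/9$ for all $y\in H':=\bigcup_bH_b'$. Since $\|\chi_{[-t,t]}^\perp f\|_{2,\tau}\to0$ as $t\to\infty$, (m1) and (m4) give $t_0$ such that
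$$m\big(\chi_{[-t_0,t_0]}^\perp\,y\,\chi_{[-t_0,t_0]}^\perp\big)\le\eta\qquad(y\in H').\tag{8}$$

From now on, consider only those $j>t_0$ with $\overline\Lambda\cap G_j=\emptyset$. Put
$$\Gamma_j=[-b_j-j,\,-a_j+j].$$
This interval is disjoint from $[-t_0,t_0]$, and $\pm(\Gamma_j-[-t_0,t_0])\subset G_j$. Lemma 4(b) and (8) therefore give
$$m(\chi_{\Gamma_j}y)\le\eta,\qquad m(y\chi_{\Gamma_j})\le\eta\qquad(y\in H').$$

By (m4), we can choose $t_j\ge b_j+j$ so that the projection $F_j=\chi_{[-t_j,t_j]}^\perp$ satisfies $m(g_jF_jy)\le\eta$ and $m(yF_jg_j)\le\eta$ for all $y\in H'$. Put $U_j=[-t_j,t_j]\setminus\Gamma_j$. Then $1=\chi_{U_j}+\chi_{\Gamma_j}+F_j$, so
$$y=\chi_{U_j}y\chi_{U_j}+\chi_{\Gamma_j}y+F_jy+\chi_{U_j}y\chi_{\Gamma_j}+\chi_{U_j}yF_j.$$
Compressing by $g_j$ and using (m1), we obtain $m(g_jyg_j)\le5m(\chi_{U_j}y\chi_{U_j})+20\eta$. With (7), this yields
$$\operatorname*{Av}_{a,b}m\big(\chi_{U_j}T_{ab}(x_{J,w})\chi_{U_j}\big)\ge\eta\tag{9}$$
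for all good $J\subset I_j$ and all unitaries $w\in D$.

*Step 3: rescaling separates the windows.* Put $V_j=\{t:j\le|t|\le t_j+b_j\}$. Because $\Gamma_j$ was removed,
$$U_j+s\subset V_j\qquad(a_j\le s\le b_j).\tag{10}$$
Given $n$, choose a set $\mathcal J$ of $n$ of our indices $j$ for which the sets $V_j$ are pairwise disjoint. Put $\mathcal Q=\mathcal Q_{\max\mathcal J}$.

For $j\in\mathcal J$ and $q\in\mathcal Q$, define $z_{j,q}=qh^{1/p}u_i$ if $q\le q_i$ for some $i\in I_j$. Otherwise put $z_{j,q}=0$. Take $w=\sum_{q\in\mathcal Q}\varepsilon_qq$ with random signs. By (3),
$$x_{J,w}=12^{-1/p}\sum_{i\in J}\sum_{q\le q_i}\varepsilon_q\,e^{s_i/p}z_{j,q}.$$
Average (9) over the signs and apply (m2), (m6) and (10). For every good $J\subset I_j$,
$$\eta\le\sum_{i\in J}e^{s_i}\sum_{q\le q_i}\operatorname*{Av}_{a,b}m\big(\chi_{V_j}T_{ab}(z_{j,q})\chi_{V_j}\big).$$
Now take the expectation over $J$. The inclusion probabilities cancel the factors $e^{s_i}$, so (5) gives
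$$\frac\eta{64}\le\sum_{q\in\mathcal Q}\operatorname*{Av}_{a,b}m\big(\chi_{V_j}T_{ab}(z_{j,q})\chi_{V_j}\big).$$
Sum over $j\in\mathcal J$. The projections $\chi_{V_j}$ are orthogonal, so (m3) gives
$$\frac{n\eta}{64}\le\sum_{q\in\mathcal Q}\mathbb E\Big\|\sum_{j\in\mathcal J}\varepsilon_jz_{j,q}\Big\|_p^p.$$

Finally, $z_{j,q}=(qh)^\gamma\xi_{j,q}$ with $\|\xi_{j,q}\|_2^2\le\varphi(q)$. By Hölder's inequality, the term indexed by $q$ is at most
$$\varphi(q)^{p\gamma}(n\varphi(q))^{p/2}=\varphi(q)n^{p/2}.$$
Thus $n\eta/64\le n^{p/2}$ for every $n$. This is impossible, since $p<2$. ∎

### 4.6. Conclusion

Let $M$ be a type III factor. Choose $M_0\subset M$ by (F5) and carry out the construction of §4.4. Take $N=M$, with any faithful normal state, and put
$$\Lambda=\bigcup_{j\text{ even}}\{t:2^{n_j}\le|t|<2^{n_{j+1}}\}.$$
By Lemma 4(a), $L_p(M)=X_\Lambda\oplus X_{\mathbb R\setminus\Lambda}$.

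By (4), the closure of $\Lambda$ misses $G_j$ for all odd $j$, and the closure of its complement misses $G_j$ for all even $j$. By Proposition 8, neither summand contains a copy of $L_p(M_0)$. Since $L_p(M_0)\subset L_p(M)$, neither contains a copy of $L_p(M)$.

Taking duals and using reflexivity shows that $L_{p'}(M)$ is not primary either. This proves Theorem B. ∎
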